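\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cC}{{\cal C}}

\begin{document}

\title{TAP Complexity, its Prefactor and the Law of the Isolated Eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bray and Moore (BM) formula gives the annealed TAP complexity of the Sherrington-Kirkpatrick model at every temperature below the critical one. All solutions are counted, the modulus of the determinant is kept, and the Plefka condition is derived rather than assumed. We then resolve the singular point at which the isolated eigenvalue of the Hessian vanishes, by combining a rigorous cavity computation with a Ward identity that is exact at finite size. The eigenvalue is of order $N^{-1/2}$ and its modulus follows a Rayleigh law. Minima and saddles are paired, and the barrier between partners is of order $N^{-1/2}$, with an explicit distribution. The prefactor of the exponential lies between two powers of $N$. At low temperature it is an explicit constant times $N^{-1/2}$.
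\end{abstract}

\section{Introduction}

Bray and Moore \cite{BM} predicted in 1980 that the Thouless-Anderson-Palmer (TAP) equations \cite{TAP} of the Sherrington-Kirkpatrick (SK) model have exponentially many solutions below the critical temperature. Their computation drops the modulus of a determinant and selects one saddle point among several. Both steps have been disputed \cite{K,CGPM,CLPR}. Without the modulus the count equals one by the Morse theorem, and indeed the BM saddle point breaks a supersymmetry (SUSY) and has a prefactor that vanishes at all orders in $1/N$ \cite{K}. The explanation proposed in \cite{ABM,PR} is that the Hessian has an isolated eigenvalue tending to zero, and that minima are accompanied by saddles of index one.

Rizzo \cite{R} recovered the BM equations by the cavity method, giving each solution a weight $e^{-\lambda_qNq}$, where $q$ is its self-overlap. He found that two cavity fields are needed, and that the parameters $\Delta$ and $B$ of the theory obey
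\beq
\Delta+B=-2\beta\lambda_qL ,\label{rizzo}
\eeq
where $1/L$ is proportional to the isolated eigenvalue. The eigenvalue and the prefactor are thus nonzero for $\lambda_q\neq0$, and the total complexity is reached by sending $\lambda_q$ to zero after $N\to\infty$. This argument is heuristic. It also leaves undetermined what happens at $\lambda_q=0$, where almost all the solutions are.

The cavity picture was developed further in \cite{CGP,MLC}. A general formalism for SUSY breaking is given in \cite{KD}, and the quenched complexity has recently been computed with replicas in \cite{DL}. The barrier between a minimum and its saddle was studied in \cite{ABBM,AM}. In \cite{AM} it is estimated to be of order $N^{-2}$, with an eigenvalue of order $N^{-1}$, and its distribution is left open. On the rigorous side, Fan, Mei and Montanari \cite{FMM} bounded the mean modulus of the determinant. Belius, Concetti and Genovese \cite{BCG} obtained its exponential rate at a fixed magnetization, leaving the integration over the magnetizations to future work. The results of \cite{Bou,Pei} concern a different functional, the generalized TAP free energy. To our knowledge the BM formula has not been proved at any temperature below the critical one, and its positivity and stability at general temperature rest on a numerical solution of the BM equations.

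In this paper we prove the formula and describe the point $\lambda_q=0$ at finite size. We fix $\beta>1$ and zero field. The matrix $J$ is symmetric with independent centered Gaussian entries of variance $(1+\delta_{ij})/N$; as in \cite{BCG} we keep the diagonal. The TAP free energy, multiplied by $\beta$, is
\beq
F(m)=-\frac\beta2m^TJm+\sum_i\int_0^{m_i}\tanh^{-1}t\,dt-\frac{N\beta^2}{4}(1-q)^2,\qquad m\in(-1,1)^N.\label{F}
\eeq
We put $x_i=\tanh^{-1}m_i$, $u_i=1-m_i^2$ and $U={\rm diag}(u_i)$. Products of vectors are taken site by site, $\av{\cdot}$ is the average over the sites, and
\begin{gather}
q=\av{m^2},\quad a=\av{xm},\quad s=\av{x^2},\quad b=\beta^2(1-q),\quad\sigma^2=\beta^2q,\nonumber\\
\Delta=\frac{a-bq}{2q},\qquad x_p=1-\beta^2\av{u^2}.\label{defs}
\end{gather}
The Plefka condition \cite{Ple} is $x_p\ge0$. The TAP equations and the Hessian read
\beq
\beta Jm=y\equiv x+bm,\qquad H=D-\beta J-\frac{2\beta^2}{N}mm^T,\qquad D=U^{-1}+b .
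\eeq
We call $\cN$ the number of solutions and $\cN_j$ the number of those of index $j$.

Let $\gamma_{\sigma^2}$ be the centered Gaussian density of variance $\sigma^2$. With $q$ and $\Delta$ as free parameters and $m=\tanh x$, the BM action at $B=0$ is
\beq
\Phi(q,\Delta,\lambda)=-\lambda q-\Delta(1-q)-\frac{\Delta^2}{2\beta^2}+\ln\int\gamma_{\beta^2q}(x-\Delta m)\,e^{\lambda m^2}dx .
\eeq
We denote by $p(x)$ the normalized integrand, and define
\beq
\Phi(q,\Delta)=\min_\lambda\Phi(q,\Delta,\lambda),\qquad\Sigma=\sup_{0<q<1,\ \Delta\ge0}\Phi(q,\Delta).
\eeq
Let $\cM$ be the set of maximizers. At a point of $\cM$ the brackets denote averages over $p$, taken at the minimizing $\lambda$, and we introduce
\beq
\alpha=\frac{\Delta}{\sigma^2},\quad k=\frac{2\lambda}{\alpha}-\Delta,\quad\zeta=x+km,\quad\Gamma=2\av{mu\zeta^3}-6\sigma^2q,\quad n=q\Big(1+\frac k\Delta\Big).
\eeq
We also need the function
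\beq
\Psi(q,a,s)=-\frac12\ln(2\pi\sigma^2)-\frac{s}{2\sigma^2}+\frac{\Delta^2}{\beta^2},
\eeq
with $\sigma^2$ and $\Delta$ given by (\ref{defs}). We write $\Psi''$ for its Hessian and $\cC$ for the covariance matrix of $(m^2,xm,x^2)$ under $p$. A point of $\cM$ is called nondegenerate if $\cC^{-1}-\Psi''>0$. Positive constants $c,C$ depend on $\beta$ but not on $N$. Our results are the following, for every $\beta>1$.

\medskip\noindent{\bf I. The BM solution.} {\it We have $\Sigma>0$, and $\cM$ is a nonempty compact subset of $\{0<q<1,\Delta>0\}$. Each of its points solves the BM equations and has $k>0$, $x_p>0$ and $\Gamma>0$. For $\beta$ large enough $\cM$ is a single nondegenerate point.}

\medskip\noindent{\bf II. The number of solutions.} {\it For large $N$,
\beq
cN^{-1/2}e^{N\Sigma}\le\E\cN\le N^Ce^{N\Sigma}.\label{bounds}
\eeq
Moreover $\E\cN_0\sim\E\cN_1\sim\frac12\E\cN$, and $\sum_{j\ge2}\E\cN_j\le e^{-cN}\E\cN$. If $\cM$ is a single nondegenerate point, in particular for large $\beta$, then}
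\beq
\E\cN\sim\frac{\av{m^2u}}{q^2}\sqrt{\frac{\Gamma}{\pi\alpha\,x_p\det(1-\cC\Psi'')}}\ \frac{e^{N\Sigma}}{\sqrt N}.\label{pref}
\eeq

To describe a typical solution we fix $r\in\mathbb R$, put $\lambda_q=r/\sqrt N$, and normalize the measure $\E\sum_{\rm solutions}e^{-\lambda_qNq}\delta_{(m,J)}$ to a probability ${\bf P}_r$. Under ${\bf P}_r$ the pair $(q,\Delta)$ of the solution approaches $\cM$. The constants below are evaluated at the nearest point of $\cM$.

\medskip\noindent{\bf III. The isolated eigenvalue.} {\it Let $\ell$ be the lowest eigenvalue of $H$. With ${\bf P}_r$-probability tending to one all the other eigenvalues exceed $c$. The variable $Y=n\sqrt{\alpha N/\Gamma}\,\ell$ is tight. In every limit of the joint law of $Y$ and $(q,\Delta)$, the conditional density of $Y$ is proportional to
\beq
|Y|\exp\Big[-\frac12\Big(Y+\frac{2qr}{\sqrt{\alpha\Gamma}}\Big)^2\Big].\label{law}
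\eeq
In particular for $r=0$ the law of $Y$ converges to $\frac12|Y|e^{-Y^2/2}dY$.}

\medskip\noindent{\bf IV. The barriers.} {\it There is a one-to-one pairing of minima with saddles of index one that covers a solution with ${\bf P}_0$-probability tending to one. Up to factors tending to one in probability, the partner $m'$ of $m$ has lowest eigenvalue $-\ell$, and}
\beq
|m'-m|=2|Y|\sqrt{\frac{n}{\alpha\Gamma}},\qquad F(m')-F(m)=\frac23\,\frac{Y^3}{\sqrt{\alpha^3\Gamma N}}.\label{barrier}
\eeq

These statements are annealed; we return to this limitation in the Discussion. Section 2 proves I. Section 3 contains the counting and the cavity computation, and Section 4 derives the Ward identity and proves II--IV.

We use the following standard facts \cite{V}, where $g$ is a standard Gaussian vector. If $f$ is $1$-Lipschitz, $|f(g)-\E f(g)|>t$ has probability at most $2e^{-t^2/2}$. For an $N\times N$ matrix $M$ and $t\le\sqrt N$, the event $|g^TMg-\Tr M|>t\sqrt N\|M\|$ has probability at most $2e^{-ct^2}$ (Hanson-Wright). Of two Gaussian processes with equal means, the one whose increments have larger variances has the larger expected supremum (Sudakov-Fernique). Finally $\|J\|\le3$ with probability at least $1-e^{-cN}$.

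\section{The BM Solution below the Critical Temperature}

\subsection{The Existence of a positive maximum}

The action is strictly convex in $\lambda$ and diverges as $\lambda\to\pm\infty$, so $\Phi(q,\Delta)$ is smooth. The Cauchy-Schwarz inequality gives $x^2\le(1+\Delta/\beta)[(x-\Delta m)^2+\beta\Delta m^2]$. With the choice $\lambda=-\Delta/(2\beta q)$ the integral is then at most $(1+\Delta/\beta)^{1/2}\le e^{\Delta/2\beta}$, and
\beq
\Phi(q,\Delta)\le\Delta\Big(q-1+\frac1\beta\Big)-\frac{\Delta^2}{2\beta^2}.\label{apriori}
\eeq
For $q\ge1-1/\Lambda$ the choice $\lambda=\Lambda$ gives $\Phi\le1+\ln\int\gamma_{\sigma^2}(x-\Delta m)e^{-\Lambda u}dx$. This tends to $-\infty$ as $\Lambda\to\infty$, uniformly for bounded $\Delta$. Hence if $\Sigma>0$ the supremum is attained on a compact subset of $(1-1/\beta,1)\times(0,2\beta)$.

To see that $\Sigma>0$ we take $\Delta=\lambda=\epsilon$. Under $\gamma_{\sigma^2}$, integration by parts shows that $xm/\sigma^2+m^2$ has mean $1$ and variance $\av{m^2}/\sigma^2+\av{u^2}$. Therefore, locally uniformly in $q$,
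\beq
\Phi(q,\epsilon,\epsilon)=\frac{\epsilon^2}{2}\big(\av{u^2}_{\gamma}-\beta^{-2}\big)+O(\epsilon^3).
\eeq
At $\epsilon=0$ the derivative $\partial_\lambda\Phi=\av{m^2}-q$ is positive for small $q$, because $\beta>1$, and negative near $q=1$. So for small $\epsilon$ it has a zero $q_\epsilon$ in a fixed compact subinterval of $(0,1)$, and there $\Phi(q_\epsilon,\epsilon)=\Phi(q_\epsilon,\epsilon,\epsilon)$. Any limit point of $q_\epsilon$ satisfies $q=\av{m^2}_\gamma$. The Gaussian Poincar\'e inequality, which is strict for a nonlinear function, gives $q<\beta^2q\av{u^2}_\gamma$ at such a point. Thus $\Phi(q_\epsilon,\epsilon)>0$ for small $\epsilon>0$.

\subsection{The Self-Consistency Equations and the Plefka condition}

At a point of $\cM$ the action is stationary in $\lambda$, $\Delta$ and $q$. These are the BM equations, which in our variables are
\beq
q=\av{m^2},\qquad a=\sigma^2(2\alpha q+1-q),\qquad s=\sigma^2\big[1+2\alpha a+\alpha q(k-2\sigma^2)\big].\label{BM}
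\eeq
They imply that, up to a constant,
\beq
\ln p=\frac{\alpha k}{2}m^2+\alpha xm-\frac{x^2}{2\sigma^2}=\nabla\Psi\cdot(m^2,xm,x^2).\label{lnp}
\eeq
Integration by parts gives $\av{f'}=\av{f\,[x/\sigma^2-\alpha(m+u\zeta)]}$. We take $f=m$, $f=x$ and $f=u\zeta$ in turn, noting that $(u\zeta)'=u+ku^2-2mu\zeta$. Using (\ref{BM}) we obtain
\begin{align}
\av{mu\zeta}&=q,\label{id1}\\
\av{xu\zeta}&=a+kq-2\sigma^2q,\label{id2}\\
\alpha\beta^2\big(\av{u^2\zeta^2}-q\big)&=k\,x_p.\label{id3}
\end{align}
Equation (\ref{id1}) can be written $k\av{m^2u}=\av{m(m-xu)}$. Since $\sinh x\cosh x>x$ for $x>0$, the right-hand side is the average of a positive function, and $k>0$. By (\ref{id1}) again, the left-hand side of (\ref{id3}) equals $\alpha\beta^2\av{(u\zeta-m)^2}>0$. We conclude that {\it the Plefka condition holds strictly on every solution of the BM equations with $\Delta>0$}.

\subsection{The sign of $\Gamma$}

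For a density $\mu$ on the line let $S(\mu)=-\int\mu\ln\mu+\Psi(q,a,s)$, the moments being those of $\mu$. If $q$ and $\Delta$ are computed from $\mu$ by (\ref{defs}), then for every $\lambda$
\beq
\Psi(q,a,s)=\Phi(q,\Delta,\lambda)+\av{\ln p},\label{gibbs}
\eeq
as one checks by expanding $(x-\Delta m)^2$. Thus $S(\mu)$ is $\Phi(q,\Delta,\lambda)$ minus the relative entropy of $\mu$ with respect to $p$. It follows that $S(\mu)\le\Sigma$ whenever $\Delta\ge0$, with equality for the densities $p$ of the points of $\cM$.

We deform such a $p$ by the map $x\to x+\epsilon\zeta(x)$, and denote by dots the derivatives at $\epsilon=0$. Equations (\ref{id1}) and (\ref{id2}) give
\[
\dot q=2q,\qquad\dot a=2(a+kq-\sigma^2q),\qquad\dot s=2(s+ka),\qquad\dot\Delta=k .
\]
By (\ref{lnp}) we have $\ddot S=-\av{\zeta'^2}+\av{(\ln p)''\zeta^2}+Q$, where $Q$ is the quadratic form $\Psi''$ evaluated on $(\dot q,\dot a,\dot s)$:
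\beq
Q=\frac{\dot q^2}{2q^2}+\frac{\dot q}{\sigma^2q}\Big(\dot s-\frac{s\dot q}{q}\Big)-\frac{2\alpha\dot q}{q}\Big(\dot a-\frac{a\dot q}{q}\Big)+\frac{2\dot\Delta^2}{\beta^2}.\label{Q}
\eeq
We have $\zeta'=1+ku$ and $(\ln p)''=-\sigma^{-2}+\alpha(2u+ku^2-2mu\zeta)$, and also $\av{u\zeta^2}=a+2kq-2\sigma^2q$. With (\ref{BM}) and (\ref{id3}) the three terms become
\begin{align*}
-\av{\zeta'^2}&=-1-2k(1-q)-k^2\av{u^2},\\
\av{(\ln p)''\zeta^2}&=-1-2k(1-q)-k^2\av{u^2}-2\alpha\sigma^2q-2\alpha\av{mu\zeta^3},\\
Q&=2+4k(1-q)+2k^2/\beta^2+8\alpha\sigma^2q .
\end{align*}
Their sum is $\ddot S=2k^2x_p/\beta^2-\alpha\Gamma$. At a maximum $\ddot S\le0$, and therefore
\beq
\alpha\Gamma\ge2k^2x_p/\beta^2>0 .
\eeq

\subsection{Low temperatures}

In this subsection $\beta\to\infty$, and estimates are uniform over $\cM$. We put $h=x/\beta$ and $\delta=\Delta/\beta$. Note that $S(\mu)$ is $\delta^2$ minus the relative entropy of $\mu$ with respect to $\gamma_{\sigma^2}$. Taking $h$ standard Gaussian conditioned on $|h|>\epsilon$, with $\epsilon$ small, shows that $\liminf\Sigma\ge1/2\pi$. On $\cM$ we thus have $c<\delta<2$ and $q>1-1/\beta$. The relative entropy is at most $4$, so $\av{h^2}$ is bounded.

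The last equation in (\ref{BM}) now gives $\lambda=\beta\delta+O(1)$. The density of $h$ is proportional to $\exp[-(h-\delta m)^2/2q-\lambda u]$, with a normalization bounded below. Therefore
\[
\av{u^2}\le\frac C\beta\int u^2e^{-\lambda u}dx=O(\beta^{-3}),\qquad\beta(1-q)\le\beta\av{u^2}^{1/2}\to0 .
\]
Any limiting law of $|h|$ is a Gaussian of mean $\delta$ and unit variance conditioned to be positive, and by (\ref{BM}) its mean is $2\delta$. This means $\delta=\gamma_1(\delta)/\int_{-\infty}^\delta\gamma_1$, which has exactly one positive root. So all maximizers have the same limit, in which $|h|$ has variance less than one.

Let $\mu$ be a mixture of two maximizers and perturb it to $\mu(1+\epsilon f)$, with $\av f=0$ and $\av{f^2}=1$. Then $\dot q=O(\beta^{-3/2})$, $\dot a=O(\beta)$ and $\dot s=O(\beta^2)$. By (\ref{Q}), $Q=\frac12\av{f\,hm}^2+o(1)\le\frac12+o(1)$, while the entropy contributes $-1$ to $\ddot S$. For large $\beta$ this gives nondegeneracy. It also makes $S$ strictly concave on the segment joining two maximizers, on which $\Delta>0$, so they coincide. This completes the proof of I.

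\section{Cavity method for the TAP Complexity}

From now on $q,a,s,\Delta,x_p$ are again functions of $m$. We put $\hat m=m/|m|$ and $P=1-\hat m\hat m^T$, and call $H_\perp$ the restriction of $PHP$ to the space orthogonal to $m$. For any measurable $\phi\ge0$ the Kac-Rice formula \cite{AW} reads
\beq
\E\sum_{{\rm solutions}\ m\ne0}\phi(m,J)=\int dm\,\rho(m)\,\E_m\big[\,|\det H|\,\phi\,\big].\label{KR}
\eeq
Here $\rho(m)$ is the density of $\beta Jm$ at $y$, and $\E_m$ is the average conditioned on $\beta Jm=y$. In our case (\ref{KR}) is the area formula for the projection $(m,J)\to J$ of the manifold of solutions. Under $\E_m$ the vector $Jm$ is fixed and $PJP=PWP$, where $W$ is an unconditioned copy of $J$.

The covariance of $\beta Jm$ is $\sigma^2(1+\hat m\hat m^T)$, and completing the square gives
\beq
\rho(m)\,\cD\,dm=2^{-1/2}\,\omega(x)\,dx,\qquad\cD=e^{Nb^2/2\beta^2}\prod_iu_i^{-1},\qquad\omega=e^{N\Psi(q,a,s)}.\label{omega}
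\eeq

\subsection{The Determinant and its modulus}

Let $A=D-\beta W$. We write the determinants as Grassmann integrals and average over $W$. For one determinant the quartic term is $-\frac{\beta^2}{2N}(\sum_i\bar\psi_i\psi_i)^2$. For two it is
\[
-\frac{\beta^2}{2N}\Big(S_{11}^2+S_{22}^2+2S_{12}S_{21}+2\sum_i\bar\psi^1_i\bar\psi^2_i\sum_j\psi^1_j\psi^2_j\Big),\qquad S_{ab}=\sum_i\bar\psi^a_i\psi^b_i .
\]
Decoupling these terms we obtain the exact identities
\begin{align}
\E\det A&=\E\prod_j(D_j+ig_1),\label{det1}\\
\E(\det A)^2&=\E\prod_j\big[(D_j+ig_1)(D_j+ig_2)+|z_1|^2+|z_2|^2\big].\label{det2}
\end{align}
Here $g_1,g_2$ are real and $z_1,z_2$ are complex independent centered Gaussians, all with mean square modulus $\beta^2/N$.

In (\ref{det1}) we shift the contour by $g_1\to g_1+ib$. Since $\sum_ju_j=Nb/\beta^2$, the result is $\cD\,\E\prod_j(1+ig_1u_j)e^{-ig_1u_j}$. The product is bounded in modulus by $e^{Ng_1^2\av{u^2}/2}$ and is asymptotic to this quantity. By dominated convergence, uniformly for $x_p\ge c$,
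\beq
\E\det A=(1+o(1))\,x_p^{-1/2}\,\cD .\label{meandet}
\eeq

For (\ref{det2}) we introduce the BM parameter $B\ge0$, with $d_j=u_j^{-1}+B$ and
\[
\Upsilon(B)=\av{\ln d}+\frac{(b-B)^2}{2\beta^2}.
\]
Since $\Upsilon'(0)=0$, at a minimizer of $\Upsilon$ on $[0,\infty)$ we have $\Upsilon''\ge0$, that is $\beta^2\av{d^{-2}}\le1$. We shift both $g_1$ and $g_2$ by $i(b-B)$ with this value of $B$. The Gaussian density gains a factor of modulus $e^{N(b-B)^2/\beta^2}$. Each factor of the product has modulus at most $d_j^2+\beta^2T/N$, where
\[
\frac{\beta^2T}{N}=\frac{g_1^2+g_2^2}{2}+|z_1|^2+|z_2|^2
\]
and $T$ has density $T^2e^{-T}/2$. Hence
\beq
\E(\det A)^2\le e^{2N\Upsilon(B)}\,\E(1+T/N)^N\le(N+1)^3e^{2N\Upsilon(B)}.\label{secmom}
\eeq
Being true at the minimizer, this is true for every $B\ge0$.

We now restore the conditioning and the projector. At fixed $PWP$, $\det A$ is a polynomial $\Pi(g)$ of degree two in the $N$ standardized components $g$ of $W\hat m$. Expanding in Hermite polynomials and using Cauchy-Schwarz gives $\Pi(g)^2\le(N+|g|^2)^2\,\E\Pi^2$. The conditioned $\det H$ is the value of $\Pi$ at $W\hat m=y/(\beta|m|)+2\beta q\hat m$, where $|g|^2\le CN(1+s/q)$. Furthermore $-\beta\det H_\perp$ is the coefficient of $\hat m^TW\hat m$ in $\Pi$. Therefore, for all $m\neq0$ and all $B\ge0$,
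\beq
\E_m\big[(\det H)^2+(\det H_\perp)^2\big]^{1/2}\le N^C(1+s/q)\,e^{N\Upsilon(B)}.\label{detbound}
\eeq
The rate $\min_B\Upsilon$ is the one found in \cite{BCG}. What we shall need is that the error is only polynomial and that the bound is uniform.

\subsection{The distribution of the Magnetizations}

We divide the integral (\ref{KR}) into four regions.

(a) Let $|m|<e^{-N^2}$. On a solution
\beq
Hm=m/u-x-2\beta^2qm,\label{Hm}
\eeq
so $|H\hat m|\le C|m|^2$ and $\E_m|\det H|\le C^N|m|^2$. Since $\rho\le(2\pi\sigma^2)^{-N/2}$, this region contributes at most $C^Ne^{-2N^2}$.

Outside (a), $\ln q$ ranges over an interval of length $O(N^2)$, which we cut into slices of width $1/N$. There we use (\ref{detbound}), so the estimates hold with $\det H_\perp$ in place of $\det H$ as well. By (\ref{omega}) we must integrate $N^C(1+s/q)\,\omega_B$, where
\[
\omega_B=\omega\,e^{N[B^2/2\beta^2-B(1-q)]}\prod_i(1+Bu_i).
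\]

(b) Let $\Delta\le0$. We choose the SUSY value $B=-\Delta$, which lies in $[0,\beta^2/2]$. Substituting $a=q(b-2B)$ we find
\[
\omega_B=\prod_i(1+Bu_i)\,\gamma_{\sigma^2}(x_i+Bm_i).
\]
We round $B$ down and $\ln q$ up to multiples of $1/N$, which costs a bounded factor. At fixed $B$ and $\sigma$ the product is a Gaussian probability density in the variables $x_i+Bm_i$, under which $s/\sigma^2$ has mean at most one. Thus {\it the mean number of solutions with $\Delta\le0$ is at most $N^C$}.

In the remaining regions $\Delta>0$ and we take $B=0$. We have $\Delta^2/\beta^2\le a^2/(4\beta^2q^2)\le s/4\sigma^2$.

(c) Let $s/\sigma^2>K$. Then $\omega\le(2\pi\sigma^2)^{-N/2}e^{-Ns/8\sigma^2}e^{-NK/8}$. The contribution is at most $N^C2^Ne^{-NK/8}$, which is negligible for a large constant $K$.

(d) Let $s/\sigma^2\le K$, so that $\Delta$ is bounded. By (\ref{gibbs}), for any $\lambda$,
\beq
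\omega(x)=e^{N\Phi(q,\Delta,\lambda)}\prod_ip(x_i).\label{chern}
\eeq
If $|\lambda|q$ is bounded, rounding $\ln q$ and $\Delta$ to multiples of $1/N$ changes the right-hand side by a bounded factor. In each cell we choose $\lambda$ as in Section 2.1 when $q\le1-1/\beta$ or $q$ is close to one, and we choose the minimizer otherwise. Each cell then contributes at most $N^Ce^{N\Sigma}$. This proves the upper bound in (\ref{bounds}).

Cells outside a fixed neighbourhood of $\cM$ contribute at most $e^{N(\Sigma-c)}$. In the other cells (\ref{chern}) compares the $x_i$ with independent variables that have uniformly Gaussian tails. Let $\cT(\delta)$ be the set of $x$ whose site averages are within $\delta$ of the averages over $p$ at some point of $\cM$. We require this for $x^2$, for $xm$, and for the finitely many bounded continuous functions used below. By the Chernoff bound the complement of $\cT(\delta)$ contributes at most $e^{N(\Sigma-c_\delta)}$. We may therefore fix $\cT=\cT(\delta_N)$, with $\delta_N\to0$ slowly, whose complement contributes at most $e^{N\Sigma-N^{2/3}}$. In the same way,
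\beq
\E\,\#\{\hbox{solutions with }\max_i|x_i|>\ln N\}\le e^{N\Sigma-c\ln^2N}.\label{maxx}
\eeq

For a lower bound we fix a point of $\cM$ and call $X$ the deviation of $(q,a,s)$ from its value there. By (\ref{lnp}), for small $X$,
\beq
\omega(x)=e^{N\Sigma}\exp\Big[\frac N2X^T\Psi''X+O(N|X|^3)\Big]\prod_ip(x_i).\label{laplace}
\eeq
The central limit theorem gives $\int_\cT\omega\,dx\ge c\,e^{N\Sigma}$.

\subsection{The Susceptibilities}

We fix $x\in\cT$ and use the constants $k,\alpha,\Gamma,n$ of a corresponding point of $\cM$. By result I, $x_p\ge c$. An event will be called {\it overwhelming} if its complement has probability smaller than any power of $N$, uniformly in $x\in\cT$.

We first show that $A$ has a gap. On the unit sphere the increments of $z^TWz$ have smaller variance than those of $2g\cdot z/\sqrt N$. We apply Sudakov-Fernique, write $D=(U^{-1}-\delta)+b+\delta$ with $\delta=x_p/2$, and then maximize over all $z\in\mathbb R^N$:
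\[
-\E\lambda_{\min}(A)\le\beta^2\Big\langle\frac{u}{1-\delta u}\Big\rangle-b-\delta\le\delta\Big(\frac{1-x_p}{1-\delta}-1\Big)\le-\frac{x_p^2}{4}.
\]
By concentration, with probability $1-e^{-cN}$,
\beq
A\ge x_p^2/8,\qquad\|W\|\le3 .\label{gap}
\eeq
On this event $H_\perp\ge c$, so by interlacing $H$ has at most one eigenvalue below $c$. The argument applies equally on $\cT(\delta)$ for a small fixed $\delta$. With (\ref{detbound}) and Cauchy-Schwarz it gives
\beq
\sum_{j\ge2}\E\cN_j\le e^{N(\Sigma-c)}.\label{index}
\eeq

Let $R=A^{-1}$ and $t_j=N^{-1}\Tr R^j$. A superscript $(i)$ refers to the system without the site $i$, and $W_i$ is the vector of couplings of that site. The Schur formula gives
\begin{align*}
R_{ii}^{-1}&=D_i-\beta W_{ii}-\beta^2W_i^TR^{(i)}W_i,\\
(R^2)_{ii}&=R_{ii}^2\big(1+\beta^2W_i^T(R^{(i)})^2W_i\big).
\end{align*}
By Hanson-Wright and interlacing, on an overwhelming event the two quadratic forms equal $t_1$ and $t_2$ up to $O(\epsilon_N)$, where $\epsilon_N=N^{-1/2}\ln N$. Averaging the second equation over $i$ gives $\beta^2\av{R_{ii}^2}\le1$, because $t_2$ is bounded. The first equation gives $u_i-R_{ii}=u_iR_{ii}(b-\beta^2t_1+O(\epsilon_N))$, whose average is
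\[
(b-\beta^2t_1)\big(1-\beta^2\av{u_iR_{ii}}\big)=O(\epsilon_N).
\]
By Cauchy-Schwarz the second factor is at least $1-\sqrt{1-x_p}$. We conclude that
\beq
R_{ii}^{-1}=u_i^{-1}+O(\epsilon_N),\qquad B_N\equiv b-\frac{\beta^2}{N}\Tr H_\perp^{-1}=O(\epsilon_N),\label{B0}
\eeq
where we used $\Tr H_\perp^{-1}=\Tr R+O(1)$, again by interlacing.

\subsection{The distribution of the Fields}

Whenever $H_\perp$ is invertible there are a unique vector $v=u\xi$ and a unique number $\theta$ such that
\beq
Hv=\theta m,\qquad\av{mv}=q .\label{v}
\eeq
The number $\theta$ is the Schur complement of $H_\perp$ in $H$, so $\det H=\theta\det H_\perp$. The parameter of \cite{R} is $L=\beta\av{mH^{-1}m}=\beta q/\theta$. The vector $v$ is proportional to the response that generates the second cavity field of \cite{R,CGP,MLC}, but it stays finite when $L$ diverges. We now find its distribution.

By (\ref{Hm}), $v=m+R(x-m/u+k'm)$, where $k'$ is fixed by $\av{mv}=q$. More generally, for $\iota\in\{0,1\}$ and a fixed bounded $k'$, we put
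\[
f=\iota(x-m/u)+k'm,\qquad z=Rf,\qquad\iota m+z=u\,(\iota x+k'm+\eta),
\]
the last equation being the definition of $\eta$. We claim that on an overwhelming event, for a given bounded function $\varphi$ and $j\le4$,
\beq
\max_i|\eta_i|\le C\ln N,\qquad\av{\varphi(x)\eta^j}=\av{\varphi}\,\E(\tau g)^j+o(1),\label{fields}
\eeq
where $\tau^2=\beta^2\av{z^2}$ and $g$ is a standard Gaussian.

On the event (\ref{gap}) the matrix $RU^{-1}=1-R(b-\beta W)$ is bounded. Hence $|z|\le C\sqrt N$, and the same holds for $z^{(i)}=R^{(i)}f^{(i)}$. Removing the site $i$ we have the exact relations
\[
z_i=R_{ii}(f_i+\hat\eta_i),\qquad\hat\eta_i=\beta W_i\cdot z^{(i)},\qquad z_l=z^{(i)}_l+\beta z_i(R^{(i)}W_i)_l\quad(l\ne i).
\]
Given the system without $i$, the field $\hat\eta_i$ is a centered Gaussian of variance $\beta^2|z^{(i)}|^2/N$. So $|\hat\eta_i|\le\ln N$ on an overwhelming event. Since $u_if_i$ is bounded, it follows that $|z-z^{(i)}|\le C\ln N$. Inserting (\ref{B0}) in the first relation, the terms $m_i/u_i$ cancel and we get $\eta_i=\hat\eta_i+O(\epsilon_N\ln N)$.

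It remains to pass from single sites to averages. On the set (\ref{gap}) we have $z(W)-z(W')=\beta R(W)(W-W')z(W')$. Thus $z$ and $\eta$ are $C$-Lipschitz functions of the standardized entries of $W$. Consequently $\av{z^2}$, and $\av{\varphi\eta^j}$ with $\eta$ truncated at $C\ln N$, have Lipschitz constants $O(N^{-1/2}\ln^3N)$. Extending them to all $W$ with the same constants, we see that they are within $N^{-1/3}$ of their means on an overwhelming event. The means are given by the Gaussian law of $\hat\eta_i$, and (\ref{fields}) follows.

For $\iota=0$ and $k'=1$ we obtain
\beq
\av{mRm}=\av{m^2u}+o(1).\label{mRm}
\eeq
For $\iota=1$ and $k'=k$, equation (\ref{id1}) shows that $\av{m(m+z)}=q+o(1)$. The true $v$ therefore differs from $m+z$ by $o(1)Rm$, a correction controlled by the case $\iota=0$. Thus $\xi=\zeta+\eta$ with $\eta$ obeying (\ref{fields}). The variance satisfies
\[
\tau^2=\beta^2\av{(u\zeta-m)^2}+\beta^2\av{u^2}\tau^2+o(1),
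\]
and (\ref{id3}) gives $\tau^2=k/\alpha+o(1)$. In particular
\beq
\av{v^2}=n+o(1),\qquad\Gamma_N\equiv2\av{mu\xi^3}-6\beta^2q\av{v^2}=\Gamma+o(1).\label{GammaN}
\eeq
In the second relation the two terms $\pm6q\tau^2$ cancel by (\ref{id1}). Note that $N\Gamma_N$ is the third derivative of $F$ in the direction $v$.

\subsection{The Reweighting}

On the manifold of nonzero solutions $(m,J)$ we define the measure $\nu$ by
\[
\int\phi\,d\nu=\int dm\,\rho(m)\,\E_m\big[\,|\det H_\perp|\,\phi\,\big].
\]
By (\ref{KR}) the counting measure is $|\theta|\,d\nu$. The point of removing the factor $|\theta|$ is that $\nu$ is smooth across $\theta=0$. We also put $d\nu_r=e^{-r\sqrt Nq}d\nu$ and $\Omega_r=\int_\cT e^{-r\sqrt Nq}\omega\,dx$, so that $\Omega_r\ge ce^{N\Sigma-|r|\sqrt N}$.

Let $\cG$ be the set where $x\in\cT$, $\|J\|\le C$, $H_\perp\ge c$, $\max_i|\xi_i-x_i|\le C\ln N$, and the estimates of $B_N$, $\av{v^2}$ and $\Gamma_N$ in (\ref{B0}) and (\ref{GammaN}) hold. Given $x\in\cT$ this event is overwhelming. Using (\ref{detbound}) with Cauchy-Schwarz for $x\in\cT$, and Section 3.2 for $x\notin\cT$, we get for every fixed $j$ and $q_0>0$
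\beq
\int_{\cG^c}\big(|\theta|+1_{q\ge q_0}\big)\,d\nu_r=O(N^{-j})\,\Omega_r .\label{bad}
\eeq
Moreover $\det H_\perp=\det A\,\av{mRm}/q$. By (\ref{secmom}), restricting the average (\ref{meandet}) to an overwhelming event does not change it to leading order. Together with (\ref{omega}) and (\ref{mRm}) this gives
\beq
\nu_r(\cG)=(1+o(1))\int_\cT\frac{\av{m^2u}}{q\sqrt{2x_p}}\,e^{-r\sqrt Nq}\,\omega\,dx .\label{mass}
\eeq
What remains is to find the law of $\theta$ under $\nu_r$.

\section{On the Ward Identity}

\subsection{The identity at finite $N$}

Adding a multiple of the identity to $J$ displaces a solution in the direction $v$. We therefore consider, in the region $H_\perp>0$, two vector fields tangent to the manifold of solutions:
\beq
V:\ \ \dot m=v,\ \ \beta\dot J=\theta\,{\bf 1};\qquad\qquad V':\ \ \dot m=0,\ \ \beta\dot J=P .
\eeq
Clearly $Vx=\xi$ and $Vq=2q$. We differentiate (\ref{v}) and take the scalar product with $v$. Along $V$ we have $\av{v\dot Hv}=\Gamma_N-\theta\av{v^2}$ and $\av{m\dot v}=2q-\av{v^2}$, while along $V'$ we have $\dot H=-P$ and $\av{m\dot v}=0$. The result is
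\beq
q\,V\theta=\Gamma_N+\theta\,(2q-3\av{v^2}),\qquad q\,V'\theta=-\av{(v-m)^2}.\label{Vtheta}
\eeq

Let $\phi$ be Lipschitz with compact support in $\{H_\perp>0\}$, and suppose first that its support avoids $\theta=0$. The solutions in the support can be continued under $J\to J+t{\bf 1}$, with velocity $\beta V/\theta$. Gaussian integration by parts in this direction, applied to the sum of ${\rm sign}(\theta)\phi$ over the solutions, gives
\beq
\int\Big[V\phi-\frac{N\theta}{2\beta}\Tr J\ \phi\Big]d\nu=0 .\label{W1}
\eeq
This is a pointwise statement about the divergence of the smooth field $V$ with respect to the smooth measure $\nu$. The set $\theta\ne0$ is dense, because by (\ref{Hm}) and (\ref{Vtheta}) we have $V'\theta<0$ for almost every $m$. By continuity (\ref{W1}) holds without the restriction on the support.

A second integration by parts, along $V'$ at fixed $m$, gives
\beq
\int\Big[V'\psi-\Big(\Tr H_\perp^{-1}+\frac{N}{2\beta}\Tr PJP\Big)\psi\Big]d\nu=0 .\label{W2}
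\eeq
We subtract (\ref{W2}) with $\psi=\theta\phi$ from (\ref{W1}). Since $\beta\hat m^TJ\hat m=2(\Delta+b)$ on a solution, we obtain
\beq
\int\Big[V\phi-V'(\theta\phi)-\frac{N}{\beta^2}(\Delta+B_N)\,\theta\,\phi\Big]d\nu=0 .\label{Ward}
\eeq
{\it This identity is exact at every $N$ and holds across $\theta=0$.} If $\phi$ contains the factor $e^{-\lambda_qNq}$, the terms proportional to $N$ balance when $(\Delta+B_N)\theta=-2\beta^2q\lambda_q$, which is (\ref{rizzo}). For $\lambda_q$ of order $N^{-1/2}$ the derivative of $\phi$ with respect to $\theta$ is as large as these terms, and it fixes the whole distribution.

\subsection{The Law of the Isolated Eigenvalue}

To apply (\ref{Ward}) we need a cutoff. Consider the linear map
\[
\cL(\xi,\theta)=\big(HU\xi-\theta m,\ \av{mu\xi}\big),
\]
with the norm $(\av{\xi^2}+\theta^2)^{1/2}$ on both sides. Equation (\ref{v}) is $\cL(\xi,\theta)=(0,q)$. We have $HU=1+MU$, with $M=b-\beta J-2\beta^2mm^T/N$. So for bounded $\|J\|$ the map $\cL$ is bounded, and it is Lipschitz in $x$ for the maximum norm and in $J$ for the operator norm.

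On $\cG$ its inverse is bounded. Indeed, to solve $\cL(\xi,\theta)=(f,f_0)$ we subtract $f_0m/\av{m^2u}$ from $\xi$ and reduce to $f_0=0$. Then $U\xi=H_\perp^{-1}Pf$ is bounded, $\xi=f-MU\xi+\theta m$, and $\av{mu\xi}=0$ determines $\theta$. Conversely, $\|\cL^{-1}\|\le K$ implies $\|H_\perp^{-1}\|\le K$ and $q\ge K^{-2}$.

Let $\chi$ be the product of the indicator of $H_\perp>0$ and of smooth cutoffs in $s$, $\|J\|$ and $\|\cL^{-1}\|$, equal to one in a neighbourhood of $\cG$. It is Lipschitz and has compact support. On its support $\av{\xi^2}+\theta^2\le C$, hence $\max_i|\xi_i|\le C\sqrt N$. Therefore $V\chi$, $V'\chi$, $V\theta$, $V'\theta$ and $\Delta+B_N$ are bounded there by a power of $N$.

We put $w=\sqrt N\theta$ and insert in (\ref{Ward})
\[
\phi=f(w)\,\psi(q,\Delta)\,\chi\,e^{-r\sqrt Nq},
\]
with $f$ and $\psi$ smooth and $f'$ bounded. By (\ref{bad}) and (\ref{mass}) the complement of $\cG$ is negligible. On $\cG$ both $V\psi$ and $V'\theta$ are bounded. Let $\hat\E$ be the normalized average over $\cG$ with respect to $\nu_r$. Dividing by $\sqrt N$ we obtain
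\beq
\hat\E\,\psi\Big[(V\theta)f'(w)-\Big(\frac{\Delta+B_N}{\beta^2}\,w+2qr\Big)f(w)\Big]=O(N^{-1/2})\,\hat\E(1+|w|).\label{stein}
\eeq
We first take $\psi=1$ and $f=w$. On $\cG$ we know that $V\theta$ is bounded and $\Delta+B_N\ge c$. Hence
\beq
\hat\E w^2\le C .\label{tight}
\eeq
By (\ref{Vtheta}) and (\ref{GammaN}) we may then replace $V\theta$ by $\Gamma/q$, and by (\ref{B0}) we may drop $B_N$. Take any limit of the joint law of $w$ and $(q,\Delta)$. Since $\psi$ is arbitrary, conditionally on the point of $\cM$ it satisfies
\[
\E\Big[\frac\Gamma qf'(w)-q(\alpha w+2r)f(w)\Big]=0
\]
for all smooth $f$ with compact support. This is Stein's characterization of the Gaussian \cite{St}: as an equation for distributions it has only one normalized solution. Thus {\it under $\nu_r$ the variable $w$ is asymptotically Gaussian, with mean $-2r/\alpha$ and variance $\Gamma/(\alpha q^2)$}. The law ${\bf P}_r$ carries the extra factor $|w|$, and (\ref{tight}) allows us to pass to the limit with it.

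Finally we relate $\theta$ to $\ell$. Below the spectrum of $H_\perp$ the eigenvalue equation is
\[
\theta=\ell\,\big[1+h^TH_\perp^{-1}(H_\perp-\ell)^{-1}h\big],\qquad h=PH\hat m .
\]
Since $H_\perp\ge c$ and $|H_\perp^{-1}h|^2=\av{v^2}/q-1$, for small $\theta$ it gives $\ell=(q\theta/n)(1+o(1))$. Hence $Y=q\sqrt{\alpha/\Gamma}\,w\,(1+o(1))$, and result III follows.

\subsection{The Prefactor}

We set $r=0$. By (\ref{bad}),
\[
\E\cN=(1+o(1))\,N^{-1/2}\,\nu(\cG)\,\hat\E|w| .
\]
The limiting variances of $w$ are bounded below on the compact set $\cM$, so $\hat\E|w|\ge c$. With (\ref{mass}) this proves the lower bound in (\ref{bounds}). On $\cG$ a solution is a minimum if $w>0$ and a saddle of index one if $w<0$. The symmetry of the limiting law gives $\E\cN_0\sim\E\cN_1$, and (\ref{index}) disposes of the higher indices.

Suppose that $\cM$ is a single nondegenerate point. Under $\prod_ip(x_i)$ the vector $\sqrt NX$ in (\ref{laplace}) converges to a Gaussian of covariance $\cC$. For any $\epsilon>0$, the Chernoff bound applied to a finite net of directions shows that $|\cC^{-1/2}\sqrt NX|>t$ has probability at most $C_\epsilon e^{-(1-\epsilon)t^2/2}$ for $t\le c_\epsilon\sqrt N$. As $\cC^{-1}>\Psi''$ and $X=o(1)$ on $\cT$, the exponential in (\ref{laplace}) is uniformly integrable there. Therefore
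\[
\Omega_0\sim e^{N\Sigma}\det(1-\cC\Psi'')^{-1/2}.
\]
We combine this with (\ref{mass}) and with $\hat\E|w|\to q^{-1}\sqrt{2\Gamma/\pi\alpha}$, and obtain (\ref{pref}). This completes the proof of II.

\subsection{The Continuation of a minimum into its saddle}

We keep $r=0$ and take a solution in $\cG$ with $\max_i|x_i|\le\ln N$ and $1/K\le|w|\le K$. By (\ref{maxx}) and III these conditions hold with probability as close to one as we wish, for large $K$. Constants may now depend on $K$.

We follow the flow of $V$ from this solution, for times $|t|\le CN^{-1/2}$. Along the flow $J(t)=J+\epsilon(t){\bf 1}/\beta$, where $\dot\epsilon=\theta(t)$. In terms of the original free energy this means
\beq
\nabla F(m(t))=\epsilon(t)\,m(t),\qquad\frac{d}{dt}F(m(t))=Nq(t)\,\epsilon(t).\label{flow}
\eeq
Each zero of $\epsilon$ is thus a TAP solution of the original sample. Following a solution by varying $q$, and expanding to third order, is an idea of \cite{ABM,ABBM,AM}. We show that the expansion is valid on the required scale.

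Let $d(t)=\max_i|x_i(t)-x_i(0)|+|\epsilon(t)|$. As long as $d$ is small, $\cL^{-1}$ stays bounded, $H_\perp$ stays above a positive constant, and
\[
\av{(\xi(t)-\xi(0))^2}^{1/2}+|\theta(t)-\theta(0)|\le Cd .
\]
Hence $\max_i|\xi_i(t)|\le C\ln N+C\sqrt Nd$, and the same bound holds for $|\dot d|$. On our time interval Gronwall's inequality gives $d\le CN^{-1/2}\ln N$. So the flow exists throughout the interval, $\max_i|\xi_i(t)|\le C\ln N$, and $\Gamma_N(t)=\Gamma+o(1)$. With $\theta=\theta(0)$, equation (\ref{Vtheta}) now yields
\[
\theta(t)=\theta+\Big(\frac\Gamma q+o(1)\Big)t,\qquad\epsilon(t)=\theta t+\Big(\frac{\Gamma}{2q}+o(1)\Big)t^2 .
\]
The function $\epsilon$ is strictly convex. It has exactly one further zero in the interval, at $t_*=-(2q\theta/\Gamma)(1+o(1))$, and there $\theta(t_*)=-\theta(1+o(1))$. The solution $m'=m(t_*)$ is therefore a saddle of index one if $m$ is a minimum, and conversely.

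We define the partner of a solution as the first return of $\epsilon$ to zero when the flow is run in the direction $-{\rm sign}\,\theta$. Starting from $m'$ this rule retraces the same path, so the pairing is one-to-one. Integrating $\dot m=v$ and (\ref{flow}) we find
\[
|m'-m|=|t_*|\sqrt{Nn}\,(1+o(1)),\qquad F(m')-F(m)=\frac{2N(q\theta)^3}{3\Gamma^2}(1+o(1)).
\]
Since $q\theta=Y\sqrt{\Gamma/\alpha N}\,(1+o(1))$, these are equations (\ref{barrier}), and IV is proved.

\section{Discussion}

We have shown that the BM formula is the annealed complexity of the TAP equations in the whole spin-glass phase. The SUSY choice $B=-\Delta$ has a precise role in the proof: it shows that the sector $\Delta\le0$ contains only polynomially many solutions. In the sector $\Delta>0$ the BM equations force the Plefka condition, so that $B=0$ is the correct branch.

The two regimes of \cite{R}, minima for one sign of $\lambda_q$ and saddles for the other, are joined through a window $\lambda_q\sim N^{-1/2}$ described by (\ref{law}). At its centre the signed count averages $\theta$, whose limiting law is symmetric, and its leading term vanishes. The true count averages $|\theta|$, and this produces the factor $N^{-1/2}$ in (\ref{pref}). The possibility of an exponentially small prefactor, raised in \cite{R}, is excluded at every $\beta>1$ by (\ref{bounds}).

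By (\ref{barrier}) the barrier $\delta F$ between partners satisfies, for $z>0$,
\beq
{\bf P}_0\Big(\sqrt{\alpha^3\Gamma N}\ \delta F>z\Big)\longrightarrow\exp\Big[-\frac12\Big(\frac{3z}{2}\Big)^{2/3}\Big].
\eeq
The barriers vanish with $N$, in qualitative agreement with \cite{AM}, but the exponents differ. The estimates $N^{-1}$ and $N^{-2}$ of that work come from a shift of the curvature by $O(1/N)$, due to a subleading term added to $F$. For the functional (\ref{F}) the curvature fluctuates from one solution to another on the larger scale $N^{-1/2}$, and these fluctuations set the barrier.

Some questions remain open. Our results are annealed. The upper bounds transfer to typical samples by Markov's inequality, but we have not proved the prediction of \cite{BM} that the annealed and quenched total complexities coincide. We have proved uniqueness and nondegeneracy of the maximizer only for large $\beta$. At other temperatures (\ref{pref}) is conditional on them, while (\ref{bounds}), III and IV are not. Finally, we have treated zero field and the total count, with Gaussian diagonal couplings. It would be interesting to apply (\ref{Ward}) at fixed free energy, in particular near the point where the Plefka parameter vanishes and the isolated eigenvalue meets the band.

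\end{document}
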